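\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand\F{\mathbb{F}}
\newcommand\irr{\operatorname{Irr}}
\newcommand\cost{\operatorname{cost}}
\newcommand\tO{\widetilde{O}}
\newcommand\bG{\mathbf{G}}
\newcommand\bB{\mathbf{B}}
\newcommand\bH{\mathbf{H}}
\newcommand\bT{\mathbf{T}}
\newcommand\bU{\mathbf{U}}
\newcommand\cP{\mathcal{P}}

\title{Fast algorithms for modular group algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finite group and $\F$ an algebraically closed field whose
characteristic may divide $|G|$. We evaluate all irreducible representations
of $G$ at an element of $\F[G]$, and hence compute the group determinant, in
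$O(|G|^{\omega/2+\epsilon})$ arithmetic operations, where $\omega$ is the
matrix multiplication exponent and the implied constant depends only on
$\epsilon>0$. We also multiply in the group algebra, over any commutative
ring, in $O(|G|^{2\omega/3+\epsilon})$ operations.
\end{abstract}

\section{Introduction}

Let $G$ be a finite group, $\F$ an algebraically closed field of
characteristic $p\ge0$, and $\irr(G)$ the irreducible representations of $G$
over $\F$, each written in some basis. The {\em DFT} of
$\alpha\in\F[G]$ is the list of matrices
\[\rho(\alpha)=\sum_{g\in G}\alpha_g\,\rho(g),\qquad \rho\in\irr(G).\]
We measure its complexity by the size of a non-uniform arithmetic circuit, so
anything that depends only on $G$ and $\F$ is a constant. The matrices have
at most $|G|$ entries altogether, and direct evaluation takes $O(|G|^2)$
operations.

When $p$ does not divide $|G|$, a long line of work led to the bound
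$O(|G|^{\omega/2+\epsilon})$ for every group \cite{Uma}. The algorithms in
this line restrict a representation to a subgroup and split it into
irreducibles. In the {\em modular} case, where $p$ divides $|G|$, that step
fails. The DFT is then the quotient map of $\F[G]$ by its radical, and the DFT
of a subgroup may discard almost everything that is needed for $G$. For
example, the DFT of $\mathrm{SL}_2(p)$ in characteristic $p$ has about $|G|/3$
outputs, while the DFT of its Borel subgroup, of order $p(p-1)$, has only
$p-1$. Nor can the known circuits simply be reduced modulo $p$, because their
constants have $p$ in the denominator.

In this paper we settle the modular case: exponent $\omega/2$ is attained for
every finite group in every characteristic, with a constant that does not
depend on the characteristic (Theorem~\ref{thm:main}). The same bound follows
for deciding whether $\alpha$ is invertible, and for the determinant and the
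characteristic polynomial of the group matrix $(\alpha_{gh^{-1}})_{g,h}$. To
our knowledge, no subquadratic bound covering all groups had been given for
any of these problems in the modular case.

A modular DFT is not invertible, so it does not by itself give an algorithm
for multiplication in $\F[G]$. A separate argument gives exponent $2\omega/3$
for that problem, over every commutative ring (Theorem~\ref{thm:mult}); here
we do not reach $\omega/2$. With the recent bound $\omega\le9/4$
\cite{OAI,Li}, our two exponents are at most $9/8$ and $3/2$.

\subsection{Past and related work}

For the non-modular theory see \cite{CB} and \cite[Chapter 13]{BCS}. It begins
with Beth \cite{Beth} and Clausen \cite{Cla}, who treated solvable and
symmetric groups. Hsu and Umans \cite{HU} reached exponent $\omega/2$ for
groups of Lie type by using two subgroups at once, and Umans \cite{Uma}
reached it for all groups. Quasi-linear algorithms for solvable groups and for
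$\mathrm{SL}_2(q)$ were announced recently \cite{QL}. From \cite{HU,Uma} we
take the covering of $G$ by translates (Lemma~\ref{lem:translate}) and the use
of two subgroups whose product is the big Bruhat cell. Our use of Clifford
theory extends the treatment of normal subgroups of prime index in \cite{CB}.

Less is known in the modular case. Pospelov \cite{Pos} studies the bilinear
complexity of group algebras, including lower bounds for modular ones. Walters
\cite{Wal} constructs a different modular transform, the decomposition into
blocks, for cyclic and symmetric groups. If the coefficients lie in a prime
field and one counts bit operations, one can multiply by lifting to
$\mathbb{Z}[G]$, but this gives neither an arithmetic circuit over $\F$ nor a
bound on tensor rank.

One of our steps multiplies in the enveloping algebra of a solvable Lie
algebra. It builds on the reduction of products of differential operators to
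matrix products \cite{vdH,BCL}, on the standard inductive construction of
representations of such algebras \cite{Dix}, and on the power series
composition algorithm of Kinoshita and Li \cite{KL}. The exponent $2\omega/3$
also occurs in Strassen's bound for the powers of a fixed tensor \cite{Str},
and Theorem~\ref{thm:mult} can be seen as an analogue of that bound for a
chain of subgroups.

\section{Preliminaries}

Fix a real number $\beta>2$ such that $m\times m$ matrices can be multiplied
by circuits of size $O(m^\beta)$ with integer constants; $\omega$ is the
infimum of all such $\beta$. Implied constants may depend on $\beta$ and
$\epsilon$, but never on $G$ or $\F$, and $\tO$ hides logarithmic factors.

We use the following standard facts \cite{BCS,GG}. Multiplication, Taylor
shift, multipoint evaluation and Hermite interpolation of polynomials of
degree $D$ cost $\tO(D)$ in every characteristic. In a fixed number $k$ of
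variables, with points on a grid, they cost $\tO(D^k)$. A linear circuit can be
transposed at an additive cost proportional to its number of inputs and
outputs. By the Baur--Strassen theorem, all partial derivatives of a polynomial
cost at most a constant times as much as the polynomial.

\subsection{Modular representations}

Write $V_\rho$ for the module of $\rho\in\irr(G)$ and $P_\rho$ for its
projective cover. The regular module is the direct sum of $\dim V_\rho$ copies
of each $P_\rho$, so
\begin{equation}\label{eq:dims}
\sum_\rho \dim V_\rho\cdot\dim P_\rho=|G|,\qquad
\sum_\rho(\dim V_\rho)^2\le|G|,\qquad
\sum_\rho(\dim V_\rho)^\beta\le|G|^{\beta/2}.
\end{equation}
In particular a change of bases costs $O(|G|^{\beta/2})$, and we may use
whichever bases are convenient. Similarly, if $V$ is a subquotient of a module
of dimension $D$, then the matrix of $\alpha$ on $V$ is obtained from its
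matrix on the larger module in $O(D^\beta)$ operations.

\begin{lemma}[\cite{HU,Uma}]\label{lem:translate}
Let $S\subseteq G$ have size at least $|G|/w$. If the DFT of inputs supported
on $S$ costs $c$, then the DFT of all inputs costs
$O((c+|G|^{\beta/2})\,w\log|G|)$.
\end{lemma}
\begin{proof}
With positive probability, $O(w\log|G|)$ random translates $gS$ cover $G$.
Write $\alpha$ as a sum of that many terms $g\alpha'$ with $\alpha'$ supported
on $S$, and use $\rho(g\alpha')=\rho(g)\rho(\alpha')$.
\end{proof}

\subsection{Twisted group algebras and Clifford theory}\label{sec:clifford}

A {\em twisted group algebra} $A$ of $G$ is an associative algebra with a
basis $(e_g)_{g\in G}$ such that $e_1=1$ and
$e_ge_h\in\F^\times e_{gh}$. Its DFT is defined as before. Let $\cost(G)$ be
the largest complexity of such a DFT, over all twisted group algebras of $G$
and all bases. For $H\le G$, let $A_H$ be the span of the $e_h$ with $h\in H$,
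and let $\alpha|_H$ be the part of $\alpha$ supported on $H$.

Let $N$ be normal in $G$. Then $G$ permutes the irreducible representations of
$A_N$ by conjugation. Choose a representative $\sigma$ of each orbit. Let
$d=d_\sigma$ be its dimension, $I=I_\sigma$ its stabilizer, and
$g_1,\dots,g_t$ representatives of the left cosets of $I$, where $t=t_\sigma$.
For each $x$ in a transversal of $N$ in $I$, choose an invertible matrix $Y_x$
with $Y_x\sigma(a)Y_x^{-1}=\sigma(e_xae_x^{-1})$ for $a\in A_N$. We put $1$ in
the transversal and take $Y_1$ to be the identity. By Schur's lemma there is a
twisted group algebra $B_\sigma$ of $I/N$, with basis $(f_{xN})$, for which
\[\Phi_\sigma:A_I\to M_d(B_\sigma),\qquad
ae_x\mapsto\sigma(a)Y_x\cdot f_{xN}\quad(a\in A_N)\]
is an algebra homomorphism. Inducing gives a homomorphism
\[\Psi_\sigma:A\to M_{td}(B_\sigma),\qquad
\alpha\mapsto\Big(\Phi_\sigma\big((e_{g_i}^{-1}\alpha e_{g_j})|_I\big)\Big)_{i,j}.\]
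Clifford's theorem, which holds in every characteristic \cite{Cli,Dade}, says
that every irreducible representation of $A$ is obtained by applying an
irreducible representation of some $B_\sigma$ to each entry of $\Psi_\sigma$.
Since $\sum_\sigma t_\sigma d_\sigma^2\le|N|$, we have
\begin{equation}\label{eq:clifford}
\sum_\sigma(t_\sigma d_\sigma)^2\,|I_\sigma/N|
=[G:N]\sum_\sigma t_\sigma d_\sigma^2\le|G|,
\end{equation}
with equality when $A_N$ is semisimple.

\subsection{Groups of Lie type}\label{sec:lie}

We refer to \cite{GLS,Hum}. Let $\bG$ be a simple, simply connected algebraic
group of rank $r$ in characteristic $\ell>0$, with Weyl group $W$. Let $G$ be
the group of fixed points of a Steinberg endomorphism $\varsigma$. Fix a
$\varsigma$-stable maximal torus $\bT$ and $\varsigma$-stable opposite Borel
subgroups $\bB=\bT\bU$ and $\bT\bU^-$. Write $T,B,U,U^-$ for the groups of fixed
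points. Then $U$ and $U^-$ are Sylow $\ell$-subgroups of $G$, the group $T$ is
a product of at most $r$ cyclic groups, $B\cap U^-=1$, and
\[|BU^-|\ge|G|/|W|.\]
Both $|W|$ and $2^r$ are $|G|^{o(1)}$.

By the Classification Theorem, with finitely many exceptions the universal
cover of a nonabelian simple group $S$ is either such a group $G$ or a double
cover of an alternating group. In both cases it has order $O(|S|\log|S|)$.

\subsection{Substitution in power series}

\begin{lemma}\label{lem:subst}
Fix $k$, and let $\Lambda$ be $\F$ or $\F[t]/(t^{D+1})$. In the ring
$\Lambda[v_1,\dots,v_k]/(v)^{D+1}$, let $u$ be a unit and let
$\phi=(\phi_1,\dots,\phi_k)$ have zero constant term and invertible linear
part. Then the $\Lambda$-linear map $f\mapsto u\cdot f(\phi)$, its inverse, and
their transposes each cost $\tO(D^k)$ operations in $\Lambda$.
\end{lemma}
\begin{proof}
Since $\Lambda$ is local, we can reorder the $\phi_i$ so that the leading
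principal minors of the linear part are units. Then each
$\phi^{(i)}=(\phi_1,\dots,\phi_i,v_{i+1},\dots,v_k)$ is an invertible
substitution, and $\phi$ is the composite of the $k$ substitutions
$\phi^{(i)}\circ(\phi^{(i-1)})^{-1}$. Each of these changes a single variable.
Kinoshita and Li \cite[Theorem 1]{KL} compute $f(g)\bmod x^{D+1}$, for
polynomials of degree at most $D$ over any commutative ring, with $\tO(D)$
ring operations that are linear in $f$. We apply this over the ring of
truncated series in the other $k-1$ variables. The inverse map has the same
form, and the transposes follow by transposing the circuits.
\end{proof}

\section{General strategy: reduction to simple groups}

Restriction to a {\em normal} subgroup preserves semisimplicity in every
characteristic. This reduces the problem to covers of simple groups. For those
we avoid restricting irreducible modules to subgroups, and work instead in
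larger modules whose structure is transparent. We use projective modules for
Lie type with $\ell\ne p$, and permutation modules for alternating groups and
for large rank with $\ell=p$. The remaining case, bounded rank with $\ell=p$,
takes most of the work; there we use polynomial functions on $\bG$.

\subsection{The normal subgroup reduction}

\begin{theorem}\label{thm:normal}
In the setting of Section~\ref{sec:clifford}, all the $\Psi_\sigma(\alpha)$ can
be computed in $[G:N]\cost(N)+O(|G|^{\beta/2})$ operations. If $A_N$ is
semisimple, then $\bigoplus_\sigma\Psi_\sigma$ is an isomorphism.
\end{theorem}
\begin{proof}
Write $\alpha=\sum_c a_ce_c$, with $a_c\in A_N$ and $c$ running over a
transversal of $N$, and compute the DFT of every $a_c$. In block $(i,j)$ of
$\Psi_\sigma(\alpha)$, the coefficient of $f_{xN}$ is
$\sigma(e_{g_i}^{-1}a_ce_{g_i})$ times a fixed invertible matrix, where
$cN=g_ixg_j^{-1}N$. Up to a change of basis, the first factor is part of the
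DFT of $a_c$. There are $t_\sigma[G:N]$ triples $(i,j,x)$, so the remaining
cost is $O([G:N]\sum_\sigma t_\sigma d_\sigma^\beta)=O(|G|^{\beta/2})$.

Every pair $(i,c)$ arises from some triple. So if all $\Psi_\sigma(\alpha)$
vanish, then the DFT of every $a_c$ vanishes. When $A_N$ is semisimple this
forces $\alpha=0$, and the dimensions agree by (\ref{eq:clifford}).
\end{proof}

\begin{corollary}\label{cor:simple}
Let $\eta\ge\beta/2$ and $K\ge1$. If $\cost(S)\le K|S|^\eta$ for every simple
quotient $S$ of a subgroup of $G$, then $\cost(G)=O(K|G|^\eta\log|G|)$. In
particular, $\cost(G)=\tO(|G|^{\beta/2})$ for solvable $G$.
\end{corollary}
\begin{proof}
Theorem~\ref{thm:normal} and Clifford's theorem give, for a constant $K_0$,
\[\cost(G)\le[G:N]\cost(N)+\sum_\sigma(t_\sigma d_\sigma)^2\cost(I_\sigma/N)
+K_0|G|^{\beta/2}.\]
Put $K'=\max(K,K_0)$. We show by induction that
$\cost(G)\le K'|G|^\eta(2\log_2|G|-1)$ for $G\ne1$. This holds if $G$ is
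simple. Otherwise take $1\ne N\ne G$. By induction and (\ref{eq:clifford}), the
three terms are at most $K'|G|^\eta$ times $2\log_2|N|-1$, $2\log_2|G/N|-1$
and $1$, respectively. These add up to the claimed bound.

A twisted group algebra of a cyclic group of order $m$ is $\F[x]/(x^m-1)$
after rescaling the basis. Its DFT is a multipoint evaluation, of cost
$\tO(m)$. This gives the last statement.
\end{proof}

\subsection{Projective modules: Lie type in cross characteristic}

\begin{theorem}\label{thm:cross}
If $G$ is as in Section~\ref{sec:lie} and $\ell\ne p$, then the DFT of $\F[G]$
costs $|G|^{\beta/2+o(1)}$.
\end{theorem}
\begin{proof}
The group $B$ has a solvable normal subgroup $N$, of order not divisible by
$p$, such that $B/N$ is the Sylow $p$-subgroup of $T$ (trivial if $p=0$). A
twisted group algebra of a $p$-group over $\F$ becomes untwisted after
rescaling the basis. So Theorem~\ref{thm:normal} and
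Corollary~\ref{cor:simple} compute, in $\tO(|B|^{\beta/2})$ operations, an
isomorphism from $\F[B]$ to a direct sum of matrix algebras over rings
$\F[Q]$ with $Q\le B/N$. Likewise the DFT of $U^-$ is an isomorphism onto a
direct sum of matrix algebras over $\F$. Applying the two in turn computes an
isomorphism
\begin{equation}\label{eq:blocks}
\F[B\times U^-]\cong\bigoplus_i M_{c_i}(\F[Q_i])
\end{equation}
in $\tO(|G|^{\beta/2})$ operations. Here $\sum_i|Q_i|c_i^2\le|G|$.

Let $(b,u)\in B\times U^-$ act on
\[M=\bigoplus_{\rho\in\irr(G)}\operatorname{Hom}_\F(V_\rho,P_\rho)
=\bigoplus_\rho P_\rho\otimes V_\rho^*\]
by $X\mapsto bXu^{-1}$. Each $P_\rho$ is projective over $B$, and each
$V_\rho^*$ is projective over $U^-$. The rings $\F[Q]$ are local, so a
projective module over $M_c(\F[Q])$ is a direct sum of copies of the column
module $\F[Q]^c$. Choose bases of $P_\rho$ and $V_\rho^*$ that exhibit these
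decompositions. In the resulting basis, $M$ is a direct sum of spaces of
$c_i\times w_i$ matrices over $\F[Q_i]$, on which (\ref{eq:blocks}) acts by
left multiplication. By (\ref{eq:dims}), $\sum_i|Q_i|c_iw_i=\dim M=|G|$.

A product in $\F[Q_i]$ costs $\tO(2^r|Q_i|)$ by Kronecker substitution. Since
$c_i\le|G|^{1/2}$, applying an element of $\F[B\times U^-]$ to a vector of $M$
costs
\[\tO(|G|^{\beta/2})+|G|^{o(1)}\sum_i|Q_i|\,(c_i^\beta+c_i^{\beta-1}w_i)
\le|G|^{\beta/2+o(1)}.\]

By Lemma~\ref{lem:translate} we may assume that $\alpha$ is supported on
$BU^-$. Let $\pi_\rho:P_\rho\to V_\rho$ be the covering map and $s_\rho$ a
linear right inverse of it. Apply $\sum_{b,u}\alpha_{bu}(b,u^{-1})$ to the
vector $(s_\rho)_\rho\in M$, and compose the result with $\pi_\rho$. This gives
\[\sum_{b,u}\alpha_{bu}\,\pi_\rho\,b\,s_\rho\,u
=\sum_{b,u}\alpha_{bu}\,\rho(b)\rho(u)=\rho(\alpha).\]
The compositions cost $O(\sum_\rho\dim P_\rho\,(\dim V_\rho)^{\beta-1})$, which
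is $O(|G|^{\beta/2})$ by (\ref{eq:dims}).
\end{proof}

\subsection{Permutation modules: alternating groups and large rank}

For a subgroup $R$ of $G$, let $h(R)=[G:R]\,[G:N_G(R)]$. This is the number of
sets of the form $gRg'$, since these are the left cosets of the conjugates
of $R$.

\begin{lemma}\label{lem:cosets}
Let $1=R_0\le R_1\le\dots\le R_k$ be subgroups of $G$. The matrix of $\alpha$
on $\F[G/R_k]$ can be computed with $\sum_i[R_i:R_{i-1}]\,h(R_i)$ additions.
\end{lemma}
\begin{proof}
Each entry is the sum of the coefficients of $\alpha$ over a set $gR_kg'$, and
each set $gR_ig'$ is a disjoint union of $[R_i:R_{i-1}]$ sets of the previous
level.
\end{proof}

\begin{theorem}\label{thm:alt}
The DFT of a double cover of $A_n$ costs $(n!)^{\beta/2+o(1)}$.
\end{theorem}
\begin{proof}
For a partition $\lambda$ of $n$, let $S_\lambda$ be the Young subgroup,
$M^\lambda=\F[S_n/S_\lambda]$, and $\lambda'$ the conjugate partition. Put
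$H=\sum_{i\le n}1/i$, and call $\lambda$ {\em wide} if
$|S_\lambda|\ge(n/H^2)^{n/2}$. The product $|S_\lambda||S_{\lambda'}|$ is the
product of $ij$ over the cells $(i,j)$ of $\lambda$, and the sum of $1/(ij)$
over these cells is at most $H^2$. The AM--GM inequality gives
$|S_\lambda||S_{\lambda'}|\ge(n/H^2)^n$, so $\lambda$ or $\lambda'$ is wide.

Let $\lambda$ be wide, so that $\dim M^\lambda\le(n!)^{1/2+o(1)}$. Number the
$n$ points block by block, larger blocks first, and let $m_i$ be the size of
the block containing point $i$. Let $R_k$ be the subgroup of $S_\lambda$ fixing
all points after the $k$th. Then $[R_k:R_{k-1}]\le n$, and the normalizer of
$R_k$ in $S_n$ contains $R_k\times S_{n-k}$. The inequality $j!\ge m^je^{-m}$,
applied to each block, gives $|R_k|\ge e^{-n}m_1\cdots m_k$. Therefore
\[h(R_k)\le\frac{(n!)^2}{|R_k|^2(n-k)!}
\le e^{2n}\,n!\,\prod_{i\le k}\frac{n}{m_i^2}.\]
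The factors $n/m_i^2$ are nondecreasing, so the product is largest at $k=0$ or
at $k=n$. At $k=n$ it is at most $n^n/|S_\lambda|^2\le H^{2n}$. By
Lemma~\ref{lem:cosets}, the matrix of an element of $\F[S_n]$ on $M^\lambda$
costs $(n!)^{1+o(1)}$.

Every irreducible $\F[S_n]$-module is a composition factor of a Specht module,
and hence of both $M^\lambda$ and $\mathrm{sgn}\otimes M^{\lambda'}$ for some
$\lambda$ \cite{Jam}. Now let $\widetilde S_n$ be a double cover of $S_n$
containing our group, with central involution $z$. Suppose that $z$ acts
nontrivially on an irreducible module $\rho$, so that $p\ne2$. The Clifford
algebra on $n$ generators is an $\widetilde S_n$-module $\Delta$ of dimension
$2^n$ on which $z=-1$. Then $\rho$ is a quotient of
$\Delta\otimes(\Delta^*\otimes\rho)$, and $\Delta^*\otimes\rho$ is an
$S_n$-module.

It follows that every irreducible module of $\widetilde S_n$, and hence of our
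group, is a subquotient of some $V\otimes M^\lambda$ with $\dim V\le2^n$ and
$\lambda$ wide. Block $(a,b)$ of the matrix of $\alpha$ on this module is the
matrix of $\sum_g\alpha_gV(g)_{ab}\,g$ on $M^\lambda$. So each of the
$2^{O(n)}$ irreducible modules costs $(n!)^{\beta/2+o(1)}$.
\end{proof}

\begin{theorem}\label{thm:large}
For every $\epsilon>0$ there is an $r_0$ with the following property. If $G$ is
as in Section~\ref{sec:lie}, with $\ell=p$ and $r\ge r_0$, then the DFT of
$\F[G]$ costs $O(|G|^{\beta/2+\epsilon})$.
\end{theorem}
\begin{proof}
We may assume that $G$ is classical, with field parameter $q$. Then
$|G|=q^{\Theta(r^2)}$, $|T|=q^{O(r)}$, and there are $q^r$ irreducible modules.
Each has a nonzero vector fixed by the $p$-group $U$, so each is a quotient of
$\F[G/U]$. This module has dimension at most $|W||T||G|^{1/2}$.

Delete the nodes of the Dynkin diagram in their standard order, each together
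with its $\varsigma$-orbit. This gives parabolic subgroups
$G=P_0>P_1>\dots>P_k=B$, with unipotent radicals $1=R_0<R_1<\dots<R_k=U$. Each
deletion removes $O(r)$ roots, so $[R_i:R_{i-1}]=q^{O(r)}$. The group $P_i$
normalizes $R_i$, and $G/P_i$ is a union of at most $|W|$ Bruhat cells, each of
size at most $|R_i|$. Hence $h(R_i)\le|W||G|$. By Lemma~\ref{lem:cosets} the
whole DFT costs $q^{O(r)}|W|^{O(1)}|G|^{\beta/2}$. The factor in front is
$|G|^{O((\log r)/r)}$.
\end{proof}

\subsection{Polynomial functions: bounded rank}

Now let $\ell=p$ and view $\bG$ over $\F$. In this subsection constants may
depend on the root system, but not on $p$ or $\varsigma$. Let $n=\dim\bG$, and
write $u_\theta(c)$ for the element with parameter $c$ in the root subgroup of
the root $\theta$.

We take $\varsigma$ in standard form \cite{GLS}. There are a permutation
$\theta\mapsto\theta'$ of the roots, of order at most $3$, and powers
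$q_\theta$ of $p$, such that
\[\varsigma(u_\theta(c))=u_{\theta'}(\pm c^{q_\theta}),\qquad
\varsigma(\theta^\vee(c))=\theta'^\vee(c^{q_\theta}).\]
The permutation preserves the simple roots. Let $q=p^m$ be the largest
$q_\theta$. The $q_\theta$ are all equal, except in the Suzuki and Ree groups,
where $p\le3$ and they are $q$ and $q/p$. In all cases $q^n=O(|G|)$.

Let $L(\lambda)$ be the irreducible $\bG$-module of highest weight $\lambda$.
Call $\lambda$ {\em restricted} if its coordinates in the basis of fundamental
weights lie in $\{0,\dots,p-1\}$. By Steinberg's theorems \cite{Ste,Hum}, every
irreducible representation of $G$ has the form
\begin{equation}\label{eq:steinberg}
g\mapsto L(\lambda_0)(g)\otimes L(\lambda_1)(\mathrm{Fr}\,g)\otimes\dots\otimes
L(\lambda_{m-1})(\mathrm{Fr}^{m-1}g),
\end{equation}
where the $\lambda_j$ are restricted and $\mathrm{Fr}$ is the $p$th power
Frobenius map. Moreover, the restricted $L(\lambda)$ are the distinct
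irreducible modules of $\bG(\F_p)$. So they have at most
$|\bG(\F_p)|\le p^n$ matrix entries altogether.

\subsubsection{From group elements to moments}

Put coordinates $x=(x_1,\dots,x_n)$ on the big cell $\bT\bU\bU^-$ by writing
its elements as products of simple coroot elements and root elements. Each
term of the lower central series of $\bU$ is a product of root subgroups
\cite[14.4]{Bor}. We order the roots layer by layer along this series, and
likewise for $\bU^-$. The map $\mathrm{Fr}$ raises each coordinate to the $p$th
power.

Let $\cP_D$ be the span of the monomials $x^e$ with all $|e_i|\le D$, where
only the torus coordinates may have negative exponents. The weights of a
restricted $L(\lambda)$ have coordinates $O(p)$, and its root strings have
length $O(p)$. So there is a constant integer $C$ such that all its matrix
entries lie in $\cP_{Cp}$.

For $\alpha$ supported on $TUU^-$, write
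$\langle\alpha,f\rangle=\sum_g\alpha_gf(g)$.

\begin{lemma}\label{lem:moments}
If $D=O(q)$, then the moments $\langle\alpha,x^e\rangle$, for all
$x^e\in\cP_D$, can be computed in $\tO(q^n)$ operations.
\end{lemma}
\begin{proof}
We solve the transposed problem, which is to evaluate $f\in\cP_D$ on $TUU^-$.
After multiplying by a monomial we may assume that $f$ is a polynomial.

Group the coordinates into orbits under $\theta\mapsto\theta'$. The lower
central series is $\varsigma$-stable, so an orbit of root coordinates lies in
one layer. Suppose that two elements of $U$ agree in the layers before a given
one. Then their coordinates in that layer differ by a $\varsigma$-fixed vector
of the layer, and the same holds for $U^-$. So once the earlier layers are
fixed, the coordinates in an orbit of size $l\le3$ take at most $q^l$ values,
all of the form
\[b+(c,\pm c^{k_2},\dots,\pm c^{k_l}),\qquad k_i\le q^{i-1},\]
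where only $c$ varies. An orbit of torus coordinates has the same description,
with $b=0$.

To evaluate a polynomial of degree $O(q)$ in $l$ variables on such a set, shift
it by $b$, substitute the powers of $c$, and evaluate the resulting univariate
polynomial of degree $O(q^l)$. This costs $\tO(q^l)$. We process the orbits in
order. When $s$ coordinates have been processed, we hold at most $q^s$
polynomials in the other $n-s$ coordinates, so each orbit costs $\tO(q^n)$.
\end{proof}

\subsubsection{From moments to matrices, one digit at a time}

The {\em digit transform} takes a linear functional $\mu$ on $\cP_{Cp}$, given
by its values on monomials, and returns the matrices $\mu(L(\lambda))$ for all
restricted $\lambda$. Here $\mu$ is applied entrywise.

\begin{lemma}\label{lem:digits}
If $\alpha$ is supported on $TUU^-$, then its matrices in all the
representations (\ref{eq:steinberg}) can be computed with $O(m(q/p)^n)$ digit
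transforms and $\tO(q^n)$ further operations.
\end{lemma}
\begin{proof}
Put $D_m=0$ and $D_j=pD_{j+1}+Cp$, so that $D_j\le2Cp^{m-j}$. Let table $j$
consist of the numbers
\[\big\langle\alpha,\;c_0(x)\,c_1(x^p)\cdots c_{j-1}(x^{p^{j-1}})\,
x^{p^je}\big\rangle,\]
where $x^e\in\cP_{D_j}$ and each $c_i$ is a matrix entry of a restricted
$L(\lambda)$. Lemma~\ref{lem:moments} gives table $0$, and table $m$ contains
the required outputs.

Fix $c_0,\dots,c_{j-1}$ and $x^e\in\cP_{D_{j+1}}$. For $x^a\in\cP_{Cp}$, let
$\mu(x^a)$ be the entry of table $j$ with exponent $a+pe$. Then $\mu(c_j)$ is
the entry of table $j+1$ indexed by $c_0,\dots,c_j$ and $e$. So table $j+1$ is
obtained from table $j$ by $p^{nj}\cdot O(p^{n(m-j-1)})$ digit transforms.
\end{proof}

For fixed $p$ the digit transform has constant size, and we would be done. To
get a bound that is uniform in $p$, we compute it in $\tO(p^{n\beta/2})$
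operations. This takes the next two steps.

\subsubsection{Multiplying in a solvable enveloping algebra}

Let $\mathfrak l$ be a Lie algebra of dimension $k+1$ with a distinguished
nonzero central element $1$, such that $\mathfrak l/\F1$ has a complete flag of
ideals. Let $A$ be its enveloping algebra, with $1$ identified with the unit. A
basis $1,X_1,\dots,X_k$ of $\mathfrak l$ gives the Poincar\'e--Birkhoff--Witt
(PBW) basis $X_1^{e_1}\cdots X_k^{e_k}$ of $A$. Let $A_{\le D}$ be the span of
the monomials of degree at most $D$.

\begin{proposition}\label{prop:env}
Fix $k$, and let $D\ge2$ and $p>6\cdot4^kD$. Two $s\times s$ matrices over
$A_{\le D}$ can be multiplied, in any PBW basis, in
$O((s^2D^k)^{\beta/2})\cdot(\log D)^{O(1)}$ operations.
\end{proposition}
\begin{proof}
We begin with a remark on exponentials. Let $J$ be an ideal in a commutative
$\F$-algebra with $J^p=0$. In degrees below $p$, the Baker--Campbell--Hausdorff
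formula has no denominators divisible by $p$. So the elements $\exp Y$ with
$Y\in\mathfrak l\otimes J$ form a group. By successive approximation modulo
powers of $J$, each of them can be {\em straightened}, that is, written as
\[\exp(\psi)\exp(\phi_1X_1)\cdots\exp(\phi_kX_k),\qquad\psi,\phi_i\in J.\]
This expression is unique, by the PBW theorem.

As a first application, straighten $\prod_i\exp(v_iX_i)$ with respect to
another basis, modulo $(v)^{D+1}$. Comparing coefficients shows that the change
of PBW basis on $A_{\le D}$ is, up to scaling by factorials, the transpose of
$f\mapsto\exp(\psi)f(\phi)$. By Lemma~\ref{lem:subst} it costs $\tO(D^k)$. So
we may choose the basis freely.

We use induction on $k$. The case $k=0$ is matrix multiplication. For $k>0$,
choose $y\notin\F1$ such that $\F y+\F1$ is an ideal.

\smallskip\noindent{\em Case 1: $y$ is central.} The entries of the product
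are polynomials in $y$ of degree at most $2D$. Evaluate $y$ at $2D+1$ values
$c\in\F$, multiply, and interpolate. Each $A/(y-c)$ is an algebra of the same
kind with parameter $k-1$, so the bound follows by induction.

\smallskip\noindent{\em Case 2: $y$ is not central.} Write
$[X,y]=\chi(X)y+\kappa(X)1$. Replacing $y$ by $y-1$ if necessary, we may assume
that $\kappa\ne0$. Then $\mathfrak l_0=\ker\kappa$ is the normalizer of $\F y$,
a subalgebra of codimension one. Choose $x$ with $\kappa(x)=1$ and a basis
$1,z_1,\dots,z_{k-2},y$ of $\mathfrak l_0$. We order the generators as
$x,z_1,\dots,z_{k-2},y$.

Let $R$ be the algebra attached to $\mathfrak l_0/\F y$; it has parameter
$k-2$. The left $A$-module $M=A/Ay$ is also a free right $R$-module with basis
$1,x,x^2,\dots$. For $a\in A$, define a matrix $[a]$ over $R$ by
\[ax^j=\sum_ix^i\,[a]_{ij}\quad\text{in }M.\]
Then $[ab]=[a][b]$. If $a\in A_{\le D}$, then $[a]_{ij}\in R_{\le D+j}$, and
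$[a]_{ij}=0$ for $i>D+j$.

We claim that when $2D<p$, one can pass in either direction between
$a\in A_{\le D}$ and columns $0,\dots,D$ of $[a]$ in $\tO(D^k)$ operations. Put
$\Lambda=\F[t]/(t^{D+1})$. Up to factorials, these columns are the coefficients
of $a\exp(tx)\in M\otimes\Lambda$. With $v=(v_0,\dots,v_{k-2})$, write
\[E(v)=\exp(v_0x)\prod_i\exp(v_iz_i)=\sum_{|e|\le D}v^eE_e
\pmod{(v)^{D+1}},\qquad a=\sum_{|e|\le D}E_e\,a_e(y),\]
where the $a_e$ are polynomials of degree at most $D$. We have
$\exp(-tx)\,y\exp(tx)\in\eta(t)+\Lambda y$ for some $\eta(t)=-t+O(t^2)$. Hence
$y\exp(tx)=\eta(t)\exp(tx)$ in $M\otimes\Lambda$. Next, straighten over
$\Lambda[v]/(v)^{D+1}$:
\[\exp(-tx)\,E(v)\exp(tx)=\exp(\psi)\,E(\phi)\exp(\phi'y).\]
By uniqueness, $\phi=0$ when $v=0$, and $\phi=v$ when $t=0$. So $\phi$
satisfies the hypothesis of Lemma~\ref{lem:subst} over $\Lambda$. The last
factor disappears in $M$, and we obtain
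\[a\exp(tx)=\exp(tx)\sum_{|e'|\le D}b_{e'}E_{e'},\qquad
b_{e'}=\sum_{e}a_e(\eta(t))\cdot[v^e]\big(\exp(\psi)\,\phi^{e'}\big).\]
This formula has three steps. The first is $O(D^{k-1})$ univariate
substitutions $a_e\mapsto a_e(\eta)$. The second is the transpose, over
$\Lambda$, of $f\mapsto\exp(\psi)f(\phi)$ in $k-1$ variables. The third is
multiplication by $\exp(tx)$, which is $O(D^{k-2})$ products of polynomials in
$t$ and $x$. Each step is invertible, and by Lemma~\ref{lem:subst} each step
and its inverse cost $\tO(D^k)$. This proves the claim.

Now let $a,b\in A_{\le D}$. We recover $ab$ from columns $0,\dots,2D$ of
$[ab]$. These depend only on columns $0,\dots,2D$ of $[b]$ and columns
$0,\dots,3D$ of $[a]$. Applying the claim to each entry, with $2D$ or $3D$ in
place of $D$, reduces our problem to one product of matrices of size $s(4D+1)$
over $R_{\le4D}$. By induction this costs $O((s^2D^2\cdot D^{k-2})^{\beta/2})$,
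up to logarithmic factors.
\end{proof}

\subsubsection{Computing the digit transform}

\begin{lemma}\label{lem:onedigit}
The digit transform costs $\tO(p^{n\beta/2})$.
\end{lemma}
\begin{proof}
We may assume that $p$ is large.

\smallskip\noindent{\em Reduction to a convolution.} Give
$\bH=\bB\times\bU^-$ the group law $(b,y)(b',y')=(bb',y'y)$. As a variety, we
identify $\bH$ with the big cell by $(b,y)\mapsto by$. Let $v_\lambda$ be a
highest weight vector of $L(\lambda)$, and let $v_\lambda^*$ be the functional
that extracts its coefficient in a weight basis. Summing over restricted
$\lambda$, define
\[S(b,y)=\sum_\lambda v_\lambda^*\,b\,y\,v_\lambda,\qquad
K(h)=\mu\big(h'\mapsto S(hh')\big).\]
The function $h'\mapsto S(hh')$ lies in $\cP_{Cp}$, so $K$ is defined. For
$t\in\bT$, $u\in\bU$ and $y\in\bU^-$,
\[K(tu,y)=\sum_\lambda\lambda(t)\,(v_\lambda^*u)\;\mu(L(\lambda))\;(yv_\lambda),\]
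and in particular $K\in\cP_{Cp}$.

Arrange the coefficient of the monomial $\lambda(t)$ in $K$ as a matrix, with
rows indexed by monomials in $u$ and columns by monomials in $y$. This matrix
has side $O(p^{(n-r)/2})$ and equals $A_\lambda\,\mu(L(\lambda))\,B_\lambda$ for
fixed matrices $A_\lambda,B_\lambda$. The vectors $yv_\lambda$ span
$L(\lambda)$, and the functionals $v_\lambda^*u$ span its dual. So $A_\lambda$
has a left inverse and $B_\lambda$ has a right inverse. Thus $K$ yields all the
outputs in $O(p^r\cdot p^{(n-r)\beta/2})=O(p^{n\beta/2})$ operations, and it
remains to compute $K$.

\smallskip\noindent{\em Reduction to small degree.} The degree $Cp$ is too
large for Proposition~\ref{prop:env}, so we spread it over several points. Let
$d=\lfloor\delta p\rfloor$ and $D=nd$, where $\delta>0$ is a constant with
$6\cdot4^nn\delta<1$. Choose a set $Z\subset\F^\times$ of constant size with
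$d|Z|>2Cp$. A function $f\in\cP_{Cp}$ is determined by its Taylor coefficients,
of order less than $d$ in each variable, at the points of $Z^n\subset\bH$.
Hermite interpolation recovers it from them in $\tO(p^n)$ operations. (To clear
denominators, multiply by the $Cp$th power of each torus coordinate. Since
$d\le p$, this only rescales the Taylor coefficients.)

The transposed circuit writes $\mu=\sum_{z\in Z^n}\mu_z$ on $\cP_{Cp}$, where
$\mu_z$ is a linear combination of Taylor coefficients at $z$ of total order at
most $D$. We also recover $K$ by Hermite interpolation. So it suffices, for
each of the $O(1)$ pairs $w,z\in Z^n$, to compute the Taylor expansion at $w$,
to order $D$, of
\[K_z(h)=\mu_z\big(h'\mapsto S(hh')\big).\]

\smallskip\noindent{\em The local computation.} Let $\mathfrak h$ be the Lie
algebra of $\bH$, which has a complete flag of ideals, and let $A$ be its
enveloping algebra. Since $2D<p$, the space $A_{\le2D}$ is the space of
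distributions of order at most $2D$ at the identity, with convolution as the
product \cite[I.7]{Jan}. Explicitly, let $\xi_1,\dots,\xi_n$ be the root
subgroups and the curves $\theta^\vee(\sum_{i<p}v^i/i!)$ for simple $\theta$,
with tangent vectors $X_i$. Then $\prod_iX_i^{e_i}/e_i!$ sends $f$ to the
coefficient of $v^e$ in $f(\xi_1(v_1)\cdots\xi_n(v_n))$.

Hence $\mu_z(f)=a(h'\mapsto f(h'z))$ for some $a\in A_{\le D}$. Finding $a$ in
the PBW basis is a transposed change of local coordinates, which costs
$\tO(p^n)$ by Lemma~\ref{lem:subst}. For every $b\in A_{\le D}$,
\[b\big(h\mapsto K_z(wh)\big)=(ba)\big(h\mapsto S(whz)\big).\]
The right side is a fixed linear form in $ba$. By Proposition~\ref{prop:env},
applied to $\mathfrak h\oplus\F1$, it costs $\tO(p^{n\beta/2})$. By
Baur--Strassen, so do its partial derivatives with respect to the coefficients
of $b$. Up to factorials, these are the Taylor coefficients of
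$K_z(w\,\xi_1(v_1)\cdots\xi_n(v_n))$ to order $D$. One more use of
Lemma~\ref{lem:subst} converts them to the coordinates $x$.
\end{proof}

\begin{theorem}\label{thm:bounded}
If $G$ is as in Section~\ref{sec:lie}, with $\ell=p$ and $r$ bounded, then the
DFT of $\F[G]$ costs $\tO(|G|^{\beta/2})$.
\end{theorem}
\begin{proof}
By Lemmas~\ref{lem:digits} and~\ref{lem:onedigit}, inputs supported on $TUU^-$
cost $\tO((q/p)^np^{n\beta/2})\le\tO(q^{n\beta/2})$. Now use $q^n=O(|G|)$ and
Lemma~\ref{lem:translate}.
\end{proof}

\subsection{Putting it together}

\begin{theorem}[main]\label{thm:main}
For every $\epsilon>0$ there is a constant $c_\epsilon$ such that, for every
finite group $G$, every algebraically closed field $\F$ and every choice of
bases, the DFT of $\F[G]$ has an arithmetic circuit of size at most
$c_\epsilon|G|^{\omega/2+\epsilon}$. The same holds for twisted group algebras.
\end{theorem}
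\begin{proof}
Since $\beta$ can be taken arbitrarily close to $\omega$,
Corollary~\ref{cor:simple} shows that it is enough to prove
$\cost(S)=O(|S|^{\beta/2+\epsilon})$ for simple groups $S$. Cyclic groups were
treated there. Any finite set of groups can be absorbed in the constant by
using direct evaluation.

Let $S$ be nonabelian, with universal cover $G$. Every twisted group algebra of
$S$ is a quotient of $\F[G]$, and each basis element is the image of a scalar
multiple of a group element. So its DFT is a special case of the DFT of
$\F[G]$, and $|G|=O(|S|\log|S|)$. Alternating groups are covered by
Theorem~\ref{thm:alt}, and Lie type with $\ell\ne p$ by
Theorem~\ref{thm:cross}. Lie type with $\ell=p$ is covered by
Theorem~\ref{thm:large} when $r\ge r_0$, and by Theorem~\ref{thm:bounded} when
$r<r_0$.
\end{proof}

\begin{corollary}
Allowing divisions and tests for zero, $O(|G|^{\omega/2+\epsilon})$ operations
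suffice to compute the characteristic polynomial and the determinant of
$(\alpha_{gh^{-1}})_{g,h\in G}$, and so to decide whether $\alpha$ is a unit of
$\F[G]$.
\end{corollary}
\begin{proof}
This is the matrix of $\alpha$ on the regular module. Its characteristic
polynomial is the product of those of the $\rho(\alpha)$, each raised to the
multiplicity of $\rho$ as a composition factor. Keller-Gehrig's algorithm
\cite[Chapter 16]{BCS} computes the factors in $\tO(|G|^{\beta/2})$ operations
in total, by (\ref{eq:dims}). Expanding the product costs $\tO(|G|)$.
\end{proof}

\section{Multiplication in the group algebra}

The $|G|^2$ terms of a product correspond to the orbits of $G$ acting on $G^3$
by left multiplication. We choose orbit representatives so that the sum over
them is a single matrix product.

\begin{theorem}\label{thm:mult}
For every finite group $G$ and commutative ring $R$, two elements of $R[G]$ can
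be multiplied in $O(|G|^{2\omega/3+\epsilon})$ ring operations, for every
$\epsilon>0$.
\end{theorem}
\begin{proof}
Let $n=|G|$, and call the inputs $\alpha,\alpha'$. Suppose first that $G$ has a
cyclic subgroup $Z$ of index $t<n^{1/3}$. Write $\alpha=\sum_ig_ia_i$ and
$\alpha'=\sum_ja_j'g_j'$ with $a_i,a_j'\in R[Z]$. Then $t^2$ cyclic
convolutions suffice, at a total cost of $\tO(tn)\le\tO(n^{4/3})$.

Suppose now that there is no such subgroup. Lev \cite{Lev} proved that a finite
group $H$ of composite order has a proper subgroup of index at most
$|H|^{1/2}$. So there is a chain $G=H_0>H_1>\dots>H_k=1$ in which every index
$m_s=[H_{s-1}:H_s]$ is at most $n^{2/3}$.

Tile $[0,1]$ with intervals of lengths $\log_nm_s$, placing the longest first.
No interval overlaps all three thirds of $[0,1]$. Indeed, such an interval
would be longer than $1/3$ and would start before $1/3$, so it would be the
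first one and would be longer than $2/3$. Let $\log_nx_{s,i}$ be the length of
the overlap of interval $s$ with the $i$th third. Then
$\prod_sx_{s,i}=n^{1/3}$ for each $i$. For each $s$ we can choose a pair $i<j$
with $x_{s,i}x_{s,j}=m_s$, and both factors exceed $1$ for at most two values
of $s$.

Fix $s$ and its pair $i,j$. Let $\Omega_s$ be the set of right cosets of $H_s$
in $H_{s-1}$. We choose subsets $\Omega_{s,i},\Omega_{s,j}\subseteq\Omega_s$
such that $\Omega_{s,i}h$ meets $\Omega_{s,j}$ for every $h\in H_{s-1}$. If one
of the two factors is $1$, we take all of $\Omega_s$ for that index and a
single coset for the other. Otherwise we take any $\Omega_{s,i}$ of size
$\lceil m_s/x_{s,i}\rceil$. A union bound then shows that
$O((m_s/x_{s,j})\log n)$ random cosets serve as $\Omega_{s,j}$.

Fix representatives of the right cosets of $H_{s-1}$ in $G$. If $g=h\tau$ with
$h\in H_{s-1}$ and $\tau$ a representative, call $H_sh\in\Omega_s$ the $s$th
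{\em label} of $g$. It is unchanged when $g$ is multiplied on the left by
$H_s$. By our choice of subsets, every $H_{s-1}$-orbit on $G\times G$ contains
a pair whose $s$th labels lie in $\Omega_{s,i}\times\Omega_{s,j}$. From each
$H_{s-1}$-orbit choose one $H_s$-orbit of such pairs, and let $E_s$ be their
union.

Let $\mathcal D$ be the set of triples $(g_1,g_2,g_3)$ such that, for every
$s$, the pair $(g_i,g_j)$ attached to $s$ lies in $E_s$. By induction, the
first $s$ conditions select exactly one $H_s$-orbit from each $G$-orbit on
$G^3$. So $\mathcal D$ meets each $G$-orbit exactly once, and
\[\alpha\alpha'=\sum_{(g_1,g_2,g_3)\in\mathcal D}
\alpha_{g_1^{-1}g_2}\,\alpha'_{g_2^{-1}g_3}\;g_1^{-1}g_3.\]
The indicator function of $\mathcal D$ has the form
$w_{12}(g_1,g_2)\,w_{23}(g_2,g_3)\,w_{13}(g_1,g_3)$, with factors in $\{0,1\}$.
So we multiply the matrices $(w_{12}\,\alpha_{g_1^{-1}g_2})$ and
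$(w_{23}\,\alpha'_{g_2^{-1}g_3})$, and add each entry with $w_{13}=1$ to the
coefficient of $g_1^{-1}g_3$.

An element of $G$ is determined by its $k$ labels. So each $g_i$ ranges over a
set of size $O(\log^2n)\prod_s(m_s/x_{s,i})=\tO(n^{2/3})$, and the matrix
product costs $\tO(n^{2\beta/3})$.
\end{proof}

\section{Open problems}

Can every modular group algebra be multiplied with exponent $\omega/2$? The
DFT of a $p$-group in characteristic $p$ is just the sum of the coefficients,
so a different idea is needed; $2$-groups of class two are a natural first
case. It would also be useful to compute a right inverse of the modular DFT
with exponent $\omega/2$. Together with Theorem~\ref{thm:mult} and Newton
iteration, this would give division in $\F[G]$ with exponent $2\omega/3$.

\end{document}
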